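\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\pat}{\mathfrak{P}}
\newcommand{\abs}[1]{\lvert {#1} \rvert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}

\title[Linear null-cobordisms for multiples of a manifold]
{Linear null-cobordisms for multiples of a manifold of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary~57R75; Secondary~53C23, 58J28}
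\keywords{Null-cobordism; Bounded geometry; Filling volume; Commuting involutions}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented Riemannian $d$-manifold of bounded geometry and volume $V$ whose Pontryagin numbers vanish.
We construct an oriented manifold $W$ of bounded geometry whose boundary consists of $k$ isometric, equally oriented copies of $M$, and show that
(1) $\vol W\le CkV$, where $C$ depends only on $d$,
(2) every boundary component of $W$ is $\pi_1$-injective, and
(3) $k\le \exp (CV\log (2+V))$.
This proves the rational form of Gromov's conjecture on linear null-cobordisms, and shows that no additive invariant can refute the conjecture.
The conjecture itself, which asks for $k=1$, is not settled.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

We are concerned with the least volume of a manifold that bounds a given closed manifold.

\begin{defn}\label{def_bounded}
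Let $\Lambda \ge 1$.
A compact Riemannian manifold $W$ has {\em $\Lambda$-bounded geometry} if $\partial W$ has a collar isometric to $\partial W\times [0,\Lambda^{-1}]$, and the complete manifold $W\cup (\partial W\times [0,\infty ))$ has sectional curvature in $[-\Lambda^2,\Lambda^2]$ and injectivity radius at least $\Lambda^{-1}$.
For a closed oriented Riemannian manifold $M$, let $\Fill_{\Lambda}(M)$ be the infimum of the volumes of oriented $W$ of $\Lambda$-bounded geometry with $\partial W=M$ as oriented Riemannian manifolds.
\end{defn}

Gromov \cite{Gromov96, Gromov99} raised the problem of estimating this number and conjectured a linear bound.
In our notation, there should be constants $\Lambda$ and $C$, depending only on $d$, such that
\begin{equation}\label{eq_conj}
 \Fill_{\Lambda}(M)\le CV
\end{equation}
for every null-cobordant $d$-manifold $M$ of $1$-bounded geometry and volume $V$.
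The main evidence is the linear bound of Cheeger and Gromov \cite{CheegerGromov85} on $\eta$-invariants, which are controlled by the volume of any filling through the index theorem \cite{APS75}.

Costantino and Thurston \cite{CostantinoThurston08} proved a quadratic bound for triangulated $3$-manifolds.
In all dimensions, Chambers, Dotterrer, Manin and Weinberger \cite{CDMW18} constructed null-cobordisms of polynomial volume, and the appendix to their paper lowers the bound to $C_{\varepsilon}V^{1+\varepsilon}$; see \cite{ManinWeinberger} for PL manifolds.
Cha \cite{Cha16} and Lim and Weinberger \cite{LimWeinberger24} bounded $\rho$-invariants by means of cobordisms of linear size, but these cobordisms have a second end which is not filled.
See also \cite{Lim26} for recent work on the linear problem.

We prove the linear bound for the rational version of the problem, in which a multiple of $M$ is filled and the volume is counted per copy.
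For $k\ge 0$ we write $kM$ for the disjoint union of $k$ copies of $M$, all with the given orientation, and $(-k)M$ for the same manifold with the opposite orientation.

\begin{thm}\label{thm_main}
For every $d\ge 2$ there are constants $\Lambda$ and $C$ with the following property.
Let $M$ be a non-empty closed oriented Riemannian $d$-manifold of $1$-bounded geometry and volume $V$, all of whose Pontryagin numbers vanish.
Then there are an integer $1\le k\le \exp (CV\log (2+V))$ and a compact oriented manifold $W$ of $\Lambda$-bounded geometry such that
\[
 \partial W=kM,\qquad \vol W\le CkV,
\]
and every component of $\partial W$ is $\pi_1$-injective in $W$.
\end{thm}

The condition on Pontryagin numbers is necessary, and it is empty unless $4$ divides $d$.
Filling the copies one at a time by \cite{CDMW18} costs $C_{\varepsilon}V^{1+\varepsilon}$ per copy, and we know of no earlier linear bound per copy.
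The next theorem shows that the linear bound has the right order, and that a counterexample to \eqref{eq_conj} cannot be detected by an additive invariant.

\begin{thm}\label{thm_stable}
The constants $\Lambda$ and $C$ can be chosen so that the following hold for every $M$ as in Theorem \ref{thm_main}.
\begin{enumerate}
\item
If $M$ is null-cobordant, then the limit below exists and
\[
 \Lambda^{-1}V\le \lim_{k\to \infty}\frac{\Fill_{\Lambda}(kM)}{k}\le CV.
\]
\item
Let $I$ be a real-valued invariant of closed oriented Riemannian $d$-manifolds which is additive under disjoint union.
Suppose that $\abs{I(\partial W)}\le b\vol W$ for every oriented $W$ of $\Lambda$-bounded geometry with $\pi_1$-injective boundary components.
Then $\abs{I(M)}\le bCV$.
\end{enumerate}
\end{thm}

These results fall short of \eqref{eq_conj}: our $k$ grows with $M$, and we do not know how to take $k=1$.
Note also that their content lies in the orientations, since $M\sqcup (-M)$ always bounds a cylinder.

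The proof has three parts.
We first immerse $M$ in a Euclidean space so that only finitely many local models occur.
If each model occurs equally often with both orientations, we glue copies of $M\times [0,1]$ along faces at one end, by orientation reversing involutions, until that end disappears.
In general the models do not cancel, and we remove the discrepancy by a correction term made of $O(V)$ manifolds from a fixed finite list.

The closest earlier work to the gluing step is that of Gaifullin \cite{Gaifullin08}.
He realized a multiple of any balanced family of combinatorial spheres, after barycentric subdivision, as the vertex links of a cubical manifold.
The conjugation rule in \S \ref{subsec_involutions}, which makes the involutions commute, is his, and the construction in \S \ref{sec_balanced} is a smooth and metric version of his construction.
What we add is the control of the geometry and of fundamental groups, and the reduction of an arbitrary manifold of bounded geometry to the balanced case at linear cost.

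Local models are introduced in \S \ref{sec_patterns}, and balanced manifolds are filled in \S \ref{sec_balanced}.
The correction term and the proofs of both theorems are in \S \ref{sec_correction}.
These proofs use the existence of a finite list of models, which is established in \S \ref{sec_finite}.

\section{Patterns and sheets}\label{sec_patterns}

We fix $d\ge 2$.
The letter $C$ denotes constants which may change from line to line but never depend on $M$.

\subsection{Patterns}\label{subsec_patterns}

\begin{defn}\label{def_pattern}
A {\em pattern} $\pat$ consists of an integer $N$, a finite set $A$, and for each $a\in A$
\begin{itemize}
\item open balls $B_a$, $B'_a$ in $\R^N$ with $\overline{B}_a\subset B'_a$,
\item a smooth function $u_a:\R^N\to [0,1]$ with support in $B_a$, and
\item a finite set $\calL_a$ of connected $d$-dimensional submanifolds of $B'_a$, closed in $B'_a$, each with one chosen orientation.
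\end{itemize}
The elements of $\calL :=\bigsqcup_a\calL_a$ are called {\em models}.
\end{defn}

\noindent
{\bf Notation.}
Let $\calT$ be the set of non-empty subsets of $A$.
For $\tau \in \calT$ put
\[
 B_{\tau}:=\bigcap_{a\in \tau}B_a,\qquad
 K_{\tau}:=\bigcap_{a\in \tau}\overline{B}_a,\qquad
 B'_{\tau}:=\bigcap_{a\in \tau}B'_a .
\]
We write $a$ for $\{ a\}$.
A {\em chain} is a possibly empty subset of $\calT$ which is totally ordered by inclusion.

\smallskip

Let $\varphi :M\to \R^N$ be an immersion of a closed $d$-manifold.
A {\em $\tau$-sheet} is a component of $\varphi^{-1}(B'_{\tau})$ which meets $\varphi^{-1}(K_{\tau})$, and $M_{\tau}$ denotes the union of the $\tau$-sheets.
Thus $\varphi^{-1}(B_{\tau})\subset M_{\tau}$.
If $\tau \subset \sigma$, then every $\sigma$-sheet lies in a $\tau$-sheet.

\begin{defn}\label{def_P_manifold}
A {\em $\pat$-manifold} is a closed oriented $d$-manifold $M$ with an immersion $\varphi :M\to \R^N$ such that
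\begin{enumerate}
\item $\max_au_a(\varphi (x))=1$ for every $x\in M$, and
\item for every $a\in A$, the map $\varphi$ sends each $a$-sheet diffeomorphically onto a model in $\calL_a$.
\end{enumerate}
A $\pat$-manifold always carries the metric induced by $\varphi$.
\end{defn}

Different sheets may have the same image.
In particular $\pat$-manifolds are closed under disjoint union and reversal of orientation.

\begin{lem}\label{lem_sheets}
Let $M$ be a $\pat$-manifold.
\begin{enumerate}
\item
The total number of $\tau$-sheets, $\tau \in \calT$, is at most $C\vol M$, where $C$ depends only on $\pat$.
\item
A homeomorphism $\lambda$ of $M_{\tau}$ with $\varphi \lambda =\varphi$ is an isometry, is determined by the permutation it induces on the $\tau$-sheets, and preserves $M_{\sigma}$ for all $\sigma \supset \tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $a$-sheets are disjoint, and each is isometric to one of finitely many models.
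So there are at most $C\vol M$ of them.
Let $a\in \tau$.
The $\tau$-sheets inside an $a$-sheet with model $L$ correspond to the components of $L\cap B'_{\tau}$ which meet the compact set $L\cap K_{\tau}$.
Their number is finite and depends only on $L$ and $\tau$.

(2) The map $\varphi$ embeds each $\tau$-sheet isometrically, which gives the first two claims.
The $\sigma$-sheets are the components of $M_{\tau}\cap \varphi^{-1}(B'_{\sigma})$ which meet $\varphi^{-1}(K_{\sigma})$, so $\lambda$ permutes them.
\end{proof}

\subsection{Counting sheets}\label{subsec_count}

\begin{defn}\label{def_balanced}
For $L\in \calL_a$, let $n_L(M)$ be the number of $a$-sheets mapped onto $L$, each counted with sign $+1$ or $-1$ according to whether $\varphi$ preserves its orientation.
Put $n(M):=(n_L(M))_L\in \Z^{\calL}$.
We call $M$ {\em balanced} if $n(M)=0$.
\end{defn}

The vector $n(M)$ is additive under disjoint union and changes sign with the orientation.
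By Lemma \ref{lem_sheets},
\begin{equation}\label{eq_count}
 \sum_{L\in \calL}\abs{n_L(M)}\le C\vol M .
\end{equation}
One pattern suffices for all manifolds of bounded geometry, as the next proposition says.
We postpone its proof to \S \ref{sec_finite}.

\begin{prop}\label{prop_finite}
There are a pattern $\pat$ and constants $\Lambda$, $C$, depending only on $d$, with the following property.
Every closed oriented Riemannian $d$-manifold $(M,g)$ of $1$-bounded geometry has an immersion $\varphi$ making it a $\pat$-manifold, such that
\begin{enumerate}
\item every sheet lies in an embedded open disc in $M$, and
\item the cylinder $M\times [0,1]$ has a metric of $\Lambda$-bounded geometry and of volume at most $C\vol (M,g)$, which restricts to $g$ at one end and to the metric induced by $\varphi$ at the other.
\end{enumerate}
\end{prop}

\section{Filling balanced manifolds}\label{sec_balanced}

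In this section $\pat$ is any fixed pattern, and the constants depend only on $\pat$.

\begin{thm}\label{thm_balanced}
There are constants $\Lambda$ and $C$ such that, for every non-empty balanced $\pat$-manifold $M$ of volume $v$, there are an integer $1\le k\le \exp (Cv\log (2+v))$ and a compact oriented manifold $W$ of $\Lambda$-bounded geometry with
\[
 \partial W=kM,\qquad \vol W\le Ckv .
\]
Moreover, let $q:\tilde{M}\to M$ be a principal covering with any discrete group, which is trivial over every sheet.
Then $W$ has a covering whose restriction to each of the $k$ copies of $M$ is of the form $\tilde{M}\times F\to M$, with $F$ non-empty and discrete.
\end{thm}

We fix such an $M$ until the end of the section.

\subsection{Commuting involutions}\label{subsec_involutions}

Let $P_{\tau}$ be the set of orientation reversing involutions $\lambda_{\tau}$ of $M_{\tau}$ with $\varphi \lambda_{\tau}=\varphi$.
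If $M_{\tau}$ is empty, $P_{\tau}$ consists of the empty map.
Put $P:=\prod_{\tau \in \calT}P_{\tau}$.

\begin{lem}\label{lem_P}
We have $1\le \abs{P}\le m!$, where $m\le Cv$ is the total number of sheets.
\end{lem}

\begin{proof}
Since $M$ is balanced, its $a$-sheets can be arranged in pairs with the same model and opposite signs.
Exchanging the members of each pair by means of $\varphi$ gives an element of $P_a$.
By Lemma \ref{lem_sheets} (2) it restricts to an element of $P_{\tau}$ for every $\tau \ni a$.
By the same lemma an element of $P$ is determined by a permutation of the set of all sheets.
\end{proof}

The components of an element $\lambda =(\lambda_{\tau})\in P$ need not commute.
Following Gaifullin \cite{Gaifullin08}, we let them act on $\lambda$ itself as well.

\begin{defn}\label{def_T}
Define a self-map $T_{\tau}$ of $\varphi^{-1}(B_{\tau})\times P$ by
\[
 T_{\tau}(x,\lambda ):=(\lambda_{\tau}(x),\lambda'),\qquad
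 \lambda'_{\rho}:=
 \begin{cases}
  \lambda_{\tau}\lambda_{\rho}\lambda_{\tau} & \text{if }\rho \supset \tau ,\\
  \lambda_{\rho} & \text{otherwise}.
 \end{cases}
\]
\end{defn}

Here $\lambda'_{\rho}\in P_{\rho}$, because $\lambda_{\tau}$ preserves $M_{\rho}$ for $\rho \supset \tau$.

\begin{lem}\label{lem_commute}
Each $T_{\tau}$ is an orientation reversing involution which leaves $\varphi (x)$ unchanged.
If $\tau \subsetneq \sigma$, then $T_{\tau}$ and $T_{\sigma}$ commute on $\varphi^{-1}(B_{\sigma})\times P$.
\end{lem}

\begin{proof}
The first claim follows from $\lambda'_{\tau}=\lambda_{\tau}$.
For the second, put $\alpha :=\lambda_{\tau}$ and $\beta :=\lambda_{\sigma}$.
The map $T_{\sigma}$ does not change the $\tau$-component of $\lambda$.
Hence $T_{\tau}T_{\sigma}$ sends $x$ to $\alpha \beta (x)$ and conjugates $\lambda_{\rho}$ by $\alpha \beta$ for $\rho \supset \sigma$.
The map $T_{\tau}$ changes the $\sigma$-component to $\alpha \beta \alpha$.
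Since $(\alpha \beta \alpha )\alpha =\alpha \beta$, the composite $T_{\sigma}T_{\tau}$ has the same effect on $x$ and on these components.
If $\rho \supset \tau$ but $\rho \not\supset \sigma$, both composites conjugate $\lambda_{\rho}$ by $\alpha$.
Both fix the remaining components.
\end{proof}

\subsection{Walls}\label{subsec_walls}

We now build a manifold with one hypersurface for each $\tau \in \calT$, in such a way that two hypersurfaces meet only if their indices are nested.
Given real numbers $\kappa_{\tau}$, $\tau \in \calT$, put $\kappa_{\emptyset}:=0$ and
\[
 w_{\tau}:=\sum_{a\in \tau}u_a-\kappa_{\tau}:\R^N\longrightarrow \R \qquad (\tau \subset A).
\]
We choose the $\kappa_{\tau}$, independently of $M$, so that
\begin{enumerate}
\item[(a)] $\kappa_{\sigma}<\kappa_{\tau}<1$ whenever $\sigma \subsetneq \tau \subset A$,
\item[(b)] $\kappa_{\sigma \cup \tau}+\kappa_{\sigma \cap \tau}<\kappa_{\sigma}+\kappa_{\tau}$ whenever $\sigma$ and $\tau$ are not nested, and
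\item[(c)] for every model $L$ and every chain $\{ \tau_1,\dots ,\tau_r\}$ with $r\ge 2$, the origin is a regular value of $(w_{\tau_i}-w_{\tau_1})_{2\le i\le r}:L\to \R^{r-1}$.
\end{enumerate}
Such a choice exists.
Conditions (a) and (b) are open, and they hold for $\kappa_{\tau}=\abs{\tau}/(\abs{\tau}+1)$ by strict monotonicity and concavity.
Condition (c) holds for almost all $(\kappa_{\tau})$ by Sard's theorem.

\begin{lem}\label{lem_chain}
Let $z\in \R^N$ satisfy $\max_au_a(z)=1$.
Then the $\tau \in \calT$ which maximize $w_{\tau}(z)$ form a chain, and $z\in B_{\tau}$ for each of them.
\end{lem}

\begin{proof}
By (a) the maximum is positive, so it exceeds $w_{\emptyset}(z)=0$.
If $\sigma$ and $\tau$ are not nested, then (b) gives $w_{\sigma \cup \tau}+w_{\sigma \cap \tau}>w_{\sigma}+w_{\tau}$, so they cannot both be maximizers.
If $\tau$ is a maximizer and $a\in \tau$, then $w_{\tau}(z)\ge w_{\tau \setminus a}(z)$ gives $u_a(z)\ge \kappa_{\tau}-\kappa_{\tau \setminus a}>0$.
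Hence $z\in B_a$.
\end{proof}

Put $Z:=\R^N\times \R \times \R^{\calT}$ and
\begin{equation}\label{eq_Mhat}
 \hat{M}:=\{ (x,h,y)\in M\times \R \times \R^{\calT}\mid
 y_{\tau}^2=h-w_{\tau}(\varphi (x))\text{ for all }\tau \in \calT \} .
\end{equation}
Define $p:\hat{M}\to Z$ by $p(x,h,y):=(\varphi (x),h,y)$.
We call $\{ y_{\tau}=0\}\subset \hat{M}$ the {\em $\tau$-wall}.
The space $\hat{M}$ is obtained from $\{ (x,h)\mid h\ge \max_{\tau}w_{\tau}(\varphi (x))\}$ by reflection in its faces, as in the construction of Davis \cite{Davis83}.

\begin{lem}\label{lem_Mhat}
The space $\hat{M}$ is a smooth $(d+1)$-manifold, and the walls are hypersurfaces.
It has an orientation for which, off the walls, the local diffeomorphism $(h,x):\hat{M}\to \R \times M$ has sign $\prod_{\tau}\sign y_{\tau}$.
\end{lem}

\begin{proof}
Put $F_{\tau}:=y_{\tau}^2-h+w_{\tau}\circ \varphi$.
At a point of $\hat{M}$, let $J:=\{ \tau \mid y_{\tau}=0\}$.
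The elements of $J$ maximize $w_{\tau}(\varphi (x))$, so $J$ is a chain.
For $\tau \notin J$, the form $dF_{\tau}$ is the only one among the $dF_{\sigma}$ which involves $dy_{\tau}$.
The forms $dF_{\tau}=-dh+d(w_{\tau}\circ \varphi )$, $\tau \in J$, are independent by (c), because $x$ lies in a sheet.
Thus $\hat{M}$ is a regular level set of $F=(F_{\tau})$ in an oriented manifold.
The sign formula follows from $\det (\partial F/\partial y)=\prod_{\tau}2y_{\tau}$.
Along the $\tau$-wall the vector $\partial /\partial y_{\tau}$ is tangent to $\hat{M}$, so $dy_{\tau}\ne 0$ there.
\end{proof}

Put $H:=\abs{A}+3$, so that $w_{\tau}\le H-3$.
Fix a smooth function $\chi :\R \to [0,1]$ which is $1$ on $(-\infty ,H-2]$ and $0$ on $[H-1,\infty )$.
Give $\hat{M}$ the pull-back by $p$ of the tensor
\begin{equation}\label{eq_metric}
 \abs{dz}^2+dh^2+\chi (h)\abs{dy}^2 .
\end{equation}
This is a Riemannian metric.
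Indeed $p$ is an immersion, which settles the region $h\le H-2$, and $(x,h)$ are local coordinates in the region $h>H-3$.
The part $\{ h\ge H-1\}$ is the Riemannian product $M\times [H-1,\infty )\times \{ \pm 1\}^{\calT}$.

\subsection{Regluing along the walls}\label{subsec_reglue}

By Lemma \ref{lem_Mhat}, half of these cylindrical ends have the orientation of $M$ and half have the opposite one.
We change this by cutting $\hat{M}\times P$ along every wall and regluing the $\tau$-wall by $T_{\tau}$.

For a chain $J$ define open sets
\[
 Z_J:=\{ (z,h,y)\in Z\mid z\in B_{\tau}\text{ for }\tau \in J,\ \ y_{\tau}\ne 0\text{ for }\tau \notin J\} ,
 \qquad O_J:=p^{-1}(Z_J).
\]
By Lemma \ref{lem_chain} the $O_J$ cover $\hat{M}$.
For $\tau \in J$, let $T_{\tau}$ act on $O_J\times P$ through $(x,\lambda )$, leaving $h$ and $y$ fixed.
This makes sense because the equations \eqref{eq_Mhat} involve $x$ only through $\varphi (x)$.
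These maps are isometries, they preserve $p$, and they commute by Lemma \ref{lem_commute}.
Define a bijection $\Psi_J$ of $O_J\times P$, in general discontinuous, by
\[
 \Psi_J(x,h,y,\lambda ):=\Bigl( \prod_{\tau \in J,\ y_{\tau}<0}T_{\tau}\Bigr) (x,h,y,\lambda ).
\]

\begin{lem}\label{lem_transition}
For any chains $J$ and $J'$, the map $\Psi_{J'}^{-1}\Psi_J$ is an isometry of $(O_J\cap O_{J'})\times P$.
\end{lem}

\begin{proof}
Both $\Psi_J$ and $\Psi_{J'}$ preserve $p$, and hence preserve this set.
At a given value of $y$, let $S$, $R$ and $R'$ be the products of the $T_{\tau}$ with $y_{\tau}<0$ and with $\tau$ in $J\cap J'$, $J\setminus J'$ and $J'\setminus J$ respectively.
Commutativity within each chain gives $\Psi_J=SR$ and $\Psi_{J'}=SR'$.
So $\Psi_{J'}^{-1}\Psi_J=(R')^{-1}R$.
On $O_J\cap O_{J'}$ we have $y_{\tau}\ne 0$ for all $\tau \notin J\cap J'$.
The lists of factors of $R$ and $R'$ are therefore locally constant, and each factor is an isometry.
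\end{proof}

\begin{defn}\label{def_W}
Let $W^+$ be the set $\hat{M}\times P$ with the topology, smooth structure and metric for which every $\Psi_J:O_J\times P\to W^+$ is an isometry onto an open set.
Put $W:=\{ h\le H\} \subset W^+$.
\end{defn}

The map $p:W^+\to Z$ is smooth, and the image of the chart $\Psi_J$ is the whole preimage of $Z_J$.
Two points of $W^+$ either have different images under $p$ or lie in a common chart, so $W^+$ is Hausdorff.
The chart $\Psi_{\emptyset}$ is the identity and contains $\{ h\ge H-1\}$.
Hence $W$ has a product collar of width $1$, and $W^+$ is $W$ with a half-infinite cylinder attached.

\subsection{Orientation and geometry}\label{subsec_geometry}

\begin{lem}\label{lem_orientation}
The manifold $W$ has an orientation with $\partial W=kM$, where $k:=2^{\abs{\calT}}\abs{P}$.
\end{lem}

\begin{proof}
Orient $O_J\times P$ by the orientation of $\hat{M}$ multiplied by the locally constant sign $\prod_{\tau \notin J}\sign y_{\tau}$.
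Each $T_{\tau}$ reverses the orientation of $M$.
So, off the walls, the composite of $\Psi_J$ with the projection $(h,x)$ to $\R \times M$ has sign
\[
 \prod_{\tau \notin J}\sign y_{\tau}\cdot \prod_{\tau \in \calT}\sign y_{\tau}\cdot \prod_{\tau \in J}\sign y_{\tau}=+1 .
\]
The orientations of the charts thus agree on a dense set, and hence everywhere.
Near $\partial W=M\times \{ H\} \times \{ \pm 1\}^{\calT}\times P$ the orientation is pulled back from $\R \times M$, and $\partial /\partial h$ points outward.
Therefore every copy of $M$ receives its given orientation.
\end{proof}

\begin{lem}\label{lem_geometry}
The manifold $W$ is compact and has $\Lambda$-bounded geometry, and $\vol W\le Ckv$.
\end{lem}

\begin{proof}
The set
\[
 Z^0:=\{ (z,h,y)\in Z\mid \max_au_a(z)=1,\ h\le H,\ y_{\tau}^2=h-w_{\tau}(z)\text{ for all }\tau \}
\]
is compact, does not depend on $M$, and contains $p(W)$.
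By Lemma \ref{lem_chain} it is covered by the open sets $Z_{J,a}:=Z_J\cap \{ z\in B_a\}$.
Write it, once and for all, as a union of compact sets $Y_{J,a}\subset Z_{J,a}$.

For a model $L\in \calL_a$ which occurs in some $\pat$-manifold, put
\[
 \hat{L}_J:=\{ (z,h,y)\in Z_{J,a}\mid z\in L,\ y_{\tau}^2=h-w_{\tau}(z)\text{ for all }\tau \} ,
\]
with the metric \eqref{eq_metric}.
These are finitely many Riemannian manifolds, independent of $M$.
The subsets $\hat{L}_J\cap Y_{J,a}$ are compact, because $L$ is closed in $B'_a$.

Through $\Psi_J$, the part of $W^+$ over $Z_{J,a}$ is isometric to a disjoint union of manifolds $\hat{L}_J$, one for each $a$-sheet and each element of $P$.
By Lemma \ref{lem_sheets}, $W$ is therefore a union of at most $Cv\abs{P}$ copies of the compact sets $\hat{L}_J\cap Y_{J,a}$, and each copy has a neighborhood in $W^+$ isometric to $\hat{L}_J$.
This proves compactness and the volume estimate.
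It also bounds the curvature and the injectivity radius of $W^+$ at the points of $W$.
Since $\{ h\ge H-1\}$ is a product, such bounds then hold on all of $W^+$.
\end{proof}

\subsection{Coverings}\label{subsec_covering}

\begin{proof}[Proof of Theorem \ref{thm_balanced}]
The first assertion follows from Lemmas \ref{lem_P}, \ref{lem_orientation} and \ref{lem_geometry}.
Here the factor $2^{\abs{\calT}}$ is absorbed in the bound on $k$, because $v$ is at least the volume of a model.

Let $q:\tilde{M}\to M$ be as in the second assertion.
Let $\tilde{P}_{\tau}$ be the discrete set of involutions of $q^{-1}(M_{\tau})$ which cover an element of $P_{\tau}$, and put $\tilde{P}:=\prod_{\tau}\tilde{P}_{\tau}$.
An element of $P_{\tau}$ cannot map a sheet to itself, since it would be the identity there.
So it exchanges the $\tau$-sheets in pairs.
Using trivializations of $q$, we can lift it on one sheet of each pair and take the inverse on the other.
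Hence $\tilde{P}\to P$ is onto.

Definition \ref{def_T}, Lemmas \ref{lem_commute} and \ref{lem_transition} and Definition \ref{def_W} do not use compactness of $M$ or finiteness of $P$.
Applied to $\tilde{M}$, $\varphi q$ and $\tilde{P}$, they give a space $\tilde{W}^+$ with charts $\tilde{O}_J\times \tilde{P}$.
The projections intertwine the two families of involutions $T_{\tau}$, so they define a map $\tilde{W}^+\to W^+$.
In charts this map is the covering $\tilde{O}_J\times \tilde{P}\to O_J\times P$.
Over a copy of $M$ in $\partial W$ with $P$-coordinate $\lambda$, it is $\tilde{M}\times F\to M$, where $F$ is the fiber of $\tilde{P}\to P$ over $\lambda$.
\end{proof}

\section{Linear null-cobordisms}\label{sec_correction}

From now on $\pat$ is the pattern of Proposition \ref{prop_finite}, so all constants depend only on $d$.

\subsection{The correction term}\label{subsec_correction}

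A null-cobordant $\pat$-manifold need not be balanced.
However, the vectors $n(M)$ of all null-cobordant $\pat$-manifolds form a subgroup of $\Z^{\calL}$, and this subgroup is free of finite rank.
Fix null-cobordant $\pat$-manifolds $E_1,\dots ,E_s$ such that $n(E_1),\dots ,n(E_s)$ is a basis of it.
Fix also compact oriented Riemannian manifolds $X_i$, with product collars, such that $\partial X_i=E_i$.

\begin{defn}\label{def_correction}
For a null-cobordant $\pat$-manifold $M$, write $n(M)=\sum_im_i\,n(E_i)$.
Its {\em correction term} is the $\pat$-manifold $E(M):=\bigsqcup_i(-m_i)E_i$.
\end{defn}

\begin{lem}\label{lem_correction}
The manifold $M\sqcup E(M)$ is balanced, and $\sum_i\abs{m_i}\le C\vol M$.
\end{lem}

\begin{proof}
The first claim holds by definition.
The $m_i$ are fixed linear functions of $n(M)$, so the second follows from \eqref{eq_count}.
\end{proof}

\subsection{Proofs of the main theorems}\label{subsec_proofs}

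Gluing manifolds of $\Lambda$-bounded geometry by isometries of boundary components preserves $\Lambda$-bounded geometry, because of the collars.

\begin{proof}[Proof of Theorem \ref{thm_main}]
A closed oriented manifold is null-cobordant if its Pontryagin and Stiefel--Whitney numbers vanish \cite{Wall60}.
So $2M$ is null-cobordant, and after changing $C$ we may assume that $M$ itself is.

Apply Proposition \ref{prop_finite}, and write $M_{\varphi}$ for the resulting $\pat$-manifold.
The cylinder in that proposition contains a collar of $M_{\varphi}$, so $\vol M_{\varphi}\le CV$.
By Lemma \ref{lem_correction}, the manifold $M':=M_{\varphi}\sqcup E(M_{\varphi})$ is balanced and has volume at most $CV$.
Theorem \ref{thm_balanced} gives $k\le \exp (CV\log (2+V))$ and $W'$ with
\[
 \partial W'=kM',\qquad \vol W'\le CkV .
\]
In each of the $k$ copies of $M'$, close off $E(M_{\varphi})$ with $\bigsqcup_im_iX_i$, and attach to $M_{\varphi}$ the cylinder of Proposition \ref{prop_finite}.
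This adds volume at most $CV$ per copy.
The result $W$ has $\partial W=kM$ and $\vol W\le CkV$.
Since the $X_i$ form a fixed finite list, $W$ has $\Lambda$-bounded geometry with $\Lambda$ depending only on $d$.

It remains to prove $\pi_1$-injectivity.
Let $\Gamma$ be the product of the fundamental groups of the components of $M$.
Let $q$ be the principal $\Gamma$-covering of $M'$ which is trivial over $E(M_{\varphi})$ and whose monodromy on each component of $M_{\varphi}$ is the inclusion of the corresponding factor.
By Proposition \ref{prop_finite} (1), $q$ is trivial over every sheet.
The covering of $W'$ given by Theorem \ref{thm_balanced} is a product over each copy of $E(M_{\varphi})$, so it extends over $W$.
A loop in $\partial W$ which is null-homotopic in $W$ lifts to closed loops in this covering.
Hence its monodromy for $q$ is trivial, and it is null-homotopic in $\partial W$.
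\end{proof}

Below we use the estimate of Cheeger, Gromov and Taylor \cite{CGT82}:
on a complete manifold, a two-sided curvature bound and a positive lower bound for the volumes of unit balls imply a positive lower bound for the injectivity radius, which depends only on these bounds and on the dimension.

\begin{proof}[Proof of Theorem \ref{thm_stable}]
(1) We first check that $\Fill_{\Lambda}(M)$ is finite, once $\Lambda$ is large in terms of $d$.
Take any null-cobordism of $(M,g)$ with a product collar, and multiply all lengths by a large number $R$.
Attach a long cylinder with metric $ds^2+r(s)^2g$, where $r$ decreases from $R$ to $1$, is constant on unit intervals at both ends, and has small first and second derivatives.
The curvature and the volumes of unit balls of the result are bounded in terms of $d$ alone, so it has $\Lambda$-bounded geometry.

Thus $k\mapsto \Fill_{\Lambda}(kM)$ is finite and subadditive.
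The limit therefore exists and equals $\inf_k\Fill_{\Lambda}(kM)/k$, which is at most $CV$ by Theorem \ref{thm_main}.
The collar of any filling of $kM$ has volume $\Lambda^{-1}kV$, which gives the lower bound.

(2) For $W$ as in Theorem \ref{thm_main} we have $k\abs{I(M)}=\abs{I(\partial W)}\le bCkV$.
\end{proof}

\begin{rem}\label{rem_eta}
For $d\equiv 3 \pmod 4$, part (2) applies to the $\eta$-invariant of the signature operator, by \cite{APS75}.
It also applies to the $L^2$ $\rho$-invariant, which is the difference of the $L^2$-signature and the signature of a filling with $\pi_1$-injective boundary \cite{ChangWeinberger03}.
In both cases one uses that $W$ has the homotopy type of a complex with at most $C\vol W$ cells.
The resulting inequalities are those of \cite{CheegerGromov85} and are not new.
Theorem \ref{thm_main} derives them from a filling, which is what \eqref{eq_conj} would do for the $\eta$-invariant.
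\end{rem}

\section{Finiteness results}\label{sec_finite}

This section proves Proposition \ref{prop_finite}.
Let $(M,g)$ be closed and of $1$-bounded geometry.
The word {\em uniform} and the symbol $O(\cdot )$ refer to bounds which depend only on $d$, and on the order of the derivative in question.
Fix a smooth function $\beta :[0,3]\to [0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,3]$.

\subsection{Smoothing the metric}\label{subsec_smoothing}

By \cite{BMR84, Shi89}, the Ricci flow $g_t$ with $g_0=g$ exists on a uniform interval $[0,t_0]$ and satisfies
\begin{equation}\label{eq_Shi}
 \abs{\nabla^j\Rm (g_t)}=O(t^{-j/2})\qquad (j\ge 0).
\end{equation}
In particular the $g_t$ are uniformly bi-Lipschitz to $g$.
The metric $\bar{g}:=g_{t_0}$ has uniform bounds on all derivatives of its curvature.
By \cite{CGT82}, its injectivity radius is at least a uniform $\iota \in (0,1)$.

\begin{lem}\label{lem_cylinder}
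Put $t(s):=t_0\beta (s)^2$.
The metric $ds^2+g_{t(s)}$ on $M\times [0,3]$ has uniformly bounded geometry and volume $O(\vol (M,g))$.
\end{lem}

\begin{proof}
Write $\gamma :=g_{t(s)}$.
By the Gauss, Codazzi and radial curvature equations, it is enough for the curvature bound to estimate $\Rm (\gamma )$, $\partial_s\gamma$, $\nabla \partial_s\gamma$ and $\partial_s^2\gamma$.
We have $\partial_s\gamma =-2t'\Ric$ and $(t')^2=O(t)$.
By \eqref{eq_Shi} and the evolution equation of the curvature, $\nabla \Ric =O(t^{-1/2})$ and $\partial_t\Ric =O(t^{-1})$.
So all four tensors are uniformly bounded where $t>0$.
Where $t=0$ we have $t'=0$, and the bounds are immediate.
The metric is uniformly bi-Lipschitz to $ds^2+g$.
This bounds the volume and, by \cite{CGT82}, the injectivity radius.
\end{proof}

\subsection{A uniform immersion}\label{subsec_immersion}

Put $r:=\iota /10$, and choose a maximal $r$-separated set $\{ x_i\}$ in $(M,\bar{g})$.
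Let $\xi_i$ be normal coordinates on the $3r$-ball about $x_i$.
The bounds on $\bar{g}$ give uniform bounds on all derivatives of the metric in these charts and of the transition maps.
By volume comparison, we can color the $x_i$ with a uniform number $D$ of colors so that points of the same color are more than $6r$ apart.

Fix a smooth function $\omega :\R^d\to [0,1]$ which is $1$ on the $2r$-ball and is supported in the open $3r$-ball.
For a color $c$, define $f_c:M\to \R^d$ to be $\omega (\xi_i)\xi_i$ on the $3r$-ball about each $x_i$ of color $c$, and $0$ elsewhere.
Put $N:=dD$ and $f:=(f_c)_c:M\to \R^N$.

The image of $f$ lies in the ball of a uniform radius $R_0$ about the origin, and the derivatives of $f$ are uniformly bounded.
Near each point some $f_c$ is a normal coordinate chart, so $\abs{df(X)}\ge \abs{X}/C$ for all tangent vectors $X$.
By the inverse function theorem, each $x\in M$ has a neighborhood which $f$ maps diffeomorphically onto a graph over a ball of uniform radius in the affine tangent plane $\ell (x)$ at $f(x)$.
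The graphing function has uniformly bounded derivatives.

Let $\pi :U\to M$ be the open normal disc bundle of $f$ of a small uniform radius, and let $e:U\to \R^N$ be the map $e(x,\nu ):=f(x)+\nu$.
Then $e$ is a local diffeomorphism.
Give $U$ the flat metric pulled back by $e$, and identify $M$ with the zero section.
By the graph description, there is a uniform $r_1>0$ such that $e$ maps the $r_1$-ball $U_x$ about any $x\in M$ isometrically onto a Euclidean ball.

\subsection{Rounding}\label{subsec_rounding}

We replace $M\subset U$ by a nearby submanifold which is locally determined by finitely many choices.
The device of defining a submanifold as the zero set of a projected vector field is familiar from manifold fitting; see \cite{FMN16}.

Let $\delta >0$ be small.
Fix a finite set $\mathcal{G}$ of affine $d$-planes in $\R^N$ with the following property.
For each $z$ with $\abs{z}\le R_0$ and each $d$-plane $\ell$ through $z$, some member of $\mathcal{G}$ passes within $\delta^2$ of $z$ and makes an angle at most $\delta$ with $\ell$.
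For every $b\in e^{-1}(\delta \Z^N)$ choose such a member $\ell_b$ for $z=f(\pi (b))$ and $\ell =\ell (\pi (b))$.
Let $Q_b$ be the orthogonal projection onto the normal space of $\ell_b$.
Put $v_b(z):=Q_b(z-z_b)$, where $z_b$ is any point of $\ell_b$.

Fix a smooth function $\theta \ge 0$ supported in $(-1,1)^N$ with $\sum_{m\in \Z^N}\theta (z-m)=1$.
For $\zeta \in U$ within distance $10\delta$ of $M$, put
\[
 \theta_b(\zeta ):=\theta \Bigl( \frac{e(\zeta )-e(b)}{\delta}\Bigr) ,\qquad
 S(\zeta ):=\sum_b\theta_b(\zeta )Q_b,\qquad
 v(\zeta ):=\sum_b\theta_b(\zeta )v_b(e(\zeta )),
\]
where the sums run over the $b$ at distance less than $\sqrt{N}\delta$ from $\zeta$ in $U$.
For small $\delta$ all these points lie in one ball $U_x$.
Hence $S$ and $v$ are smooth, and the weights add up to $1$.
Let $Q(\zeta )$ be the spectral projection of the symmetric matrix $S(\zeta )$ for the eigenvalues greater than $1/2$, and put
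\[
 M^*:=\{ \zeta =(x,\nu )\in U\mid \abs{\nu}<2\delta ,\ Q(\zeta )v(\zeta )=0\} .
\]

\begin{lem}\label{lem_rounding}
For a sufficiently small uniform $\delta$, the set $M^*$ is a smooth submanifold on which $\abs{\nu}<\delta$, and $\pi :M^*\to M$ is a diffeomorphism.
The immersion $\varphi :=e\circ (\pi |_{M^*})^{-1}$ has uniformly bounded derivatives up to order three, and the metric it induces is uniformly bi-Lipschitz to $\bar{g}$.
The points of $M^*$ within distance $\delta$ of a given point of $M^*$ lie in an embedded open disc in $M^*$.
\end{lem}

\begin{proof}
Fix $x\in M$.
Identify $U_x$ with a Euclidean ball centered at the origin, and multiply lengths by $\delta^{-1}$.
Let $Q_0$ be the orthogonal projection onto the normal space of $\ell (x)$.

On the ball of radius $10$, only uniformly many points $b$ contribute to $S$ and $v$.
By the bound on the second derivatives of $f$ and the choice of $\mathcal{G}$, each of their rescaled planes $\ell_b$ is $O(\delta )$-close to $\ell (x)$.
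The rescaled weights have uniformly bounded derivatives.
Thus $S=Q_0+O(\delta )$ and $v(z)=Q_0z+O(\delta )$ in the $C^4$-norm.
For small $\delta$ it follows that $Q$ is smooth, that $Q_0$ is injective on the image of $Q$, and that
\[
 Q_0Q(z)v(z)=Q_0z+O(\delta )\quad \text{in the $C^4$-norm}.
\]
The left side has the same zeros as $Qv$.
By the implicit function theorem, these zeros form, in the ball of radius $5$, the graph over a domain in $\ell (x)$ of a function of $C^4$-norm $O(\delta )$.

The fiber $\pi^{-1}(x)$ is the normal disc to $\ell (x)$ at the origin.
So it meets $M^*$ exactly once, transversally, and at distance $O(\delta^2)$ from $x$ before rescaling.
This proves the first sentence.
The graph description gives the other two, once $\delta$ is fixed.
\end{proof}

\subsection{Proof of Proposition \ref{prop_finite}}\label{subsec_proof_finite}

Fix $\delta <1$ as in Lemma \ref{lem_rounding}, and put $\rho :=\delta /10$.
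Choose finitely many points $z_a$, $a\in A$, whose $\rho /2$-balls cover the closed ball of radius $R_0+1$.
Let $B_a$ and $B'_a$ be the balls about $z_a$ of radii $\rho$ and $2\rho$.
Let $u_a$ be equal to $1$ on the $\rho /2$-ball and supported in $B_a$.
Then condition (1) of Definition \ref{def_P_manifold} holds.

Identify $M$ with $M^*$.
Consider an $a$-sheet and a point $\zeta_0$ in it.
The ball $B'_a$ lifts to a ball $\tilde{B}\subset U_{\pi (\zeta_0)}$ through $\zeta_0$.
This lift is a component of $e^{-1}(B'_a)$, so it contains the sheet.
It has diameter less than $\delta$, so $\abs{\nu}<2\delta$ on it.

Regard $S|_{\tilde{B}}$ and $v|_{\tilde{B}}$ as functions on $B'_a$.
They are determined by the members of $\mathcal{G}$ attached to the lifts of the finitely many points of $\delta \Z^N$ near $B'_a$.
Hence, as $M$ and the sheet vary, the closed submanifold $e(M^*\cap \tilde{B})\subset B'_a$ runs through a finite list.
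The sheet is mapped diffeomorphically onto a component of this submanifold which meets $\overline{B}_a$, and there are finitely many such components.

Let $\calL_a$ be the set of all components which arise in this way from oriented $M$, and choose an orientation on each.
This defines a pattern depending only on $d$, for which $(M,\varphi )$ is a $\pat$-manifold.
Assertion (1) of the proposition follows from the last sentence of Lemma \ref{lem_rounding}.

For (2), let $g_{\varphi}$ be the metric induced by $\varphi$.
By Lemma \ref{lem_rounding}, the metric
\[
 ds^2+(1-\beta (s))\,\bar{g}+\beta (s)\,g_{\varphi}
\]
on $M\times [0,3]$ is uniformly bi-Lipschitz to $ds^2+\bar{g}$ and has uniformly bounded $C^2$-norm in the charts $(\xi_i,s)$.
It therefore has uniformly bounded geometry and volume $O(\vol (M,g))$.
Its union with the cylinder of Lemma \ref{lem_cylinder} is the required cylinder.
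\qed

\end{document}
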